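\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\bT}{\mathbf T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bc}{\mathbf c}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\boldsymbol\sigma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wr}{Wr}

\begin{document}
\title[The spectrum of the quantum KdV hierarchy]{Pseudodifference symbols
of complex degree and the spectrum of the quantum KdV hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
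We prove the conjecture of V.~Bazhanov, S.~Lukyanov and A.~Zamolodchikov (the
ODE/IM correspondence for excited states) which identifies the eigenvalues of
the transfer matrix and of the Baxter operator of the quantum KdV hierarchy
with the Stokes multipliers and the spectral determinants of the ``monster''
potentials. We also show that for generic parameters the number of these
potentials at level $N$ is the number of partitions of $N$.
\end{abstract}
\maketitle

\section{Introduction}

The KdV hierarchy and its second Hamiltonian structure, the classical Virasoro
algebra, have been deformed in two different ways. The first deformation keeps
the theory classical and replaces differential Lax operators by difference
ones. It goes back to E.~Frenkel and N.~Reshetikhin \cite{FR}, who observed
that the deformed Miura transformation is Baxter's formula for the eigenvalues
of a transfer matrix; the associated hierarchies were built in \cite{Fr}.
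A.~Pirozerski and M.~Semenov-Tian-Shansky \cite{PS}, following the pattern of
\cite{KhZ}, extended the Poisson bracket and the flows to the group of symbols
\begin{equation}
L=D^\alpha+u_1D^{\alpha-1}+u_2D^{\alpha-2}+\cdots \label{symb}
\end{equation}
of complex degree $\alpha$, where $D$ is a shift operator.

The second deformation is quantization. The Poisson algebra now becomes the
Virasoro algebra with central charge $13-6(g+g^{-1})$, and the trace of the
monodromy of the Hill operator becomes a commuting family of operators
$\bT(\lambda)$ in the Fock module with momentum $k/2$. This family was
introduced by V.~Bazhanov, S.~Lukyanov and A.~Zamolodchikov \cite{BLZ},
together with the solution $\bA(\lambda)$ of Baxter's equation
\begin{equation}
\bT(\lambda)\bA(\lambda)=e^{i\pi k}\bA(q\lambda)+e^{-i\pi k}\bA(q^{-1}\lambda),
\qquad \bA(0)=1,\quad q=e^{2\pi ig}. \label{TQ}
\end{equation}

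Behind both constructions stands the wish to describe the spectrum of a quantum
system by classical linear operators. For the vacuum of the quantum KdV
hierarchy such a description was found by P.~Dorey and R.~Tateo \cite{DT} and
in \cite{BLZv}. For the states of level $N$ the authors of \cite{BLZm} proposed
the \emph{monster potentials}
\begin{equation}
x^{2\alpha-2}+\frac{\ell(\ell+1)}{x^2}
-2\frac{d^2}{dx^2}\sum_{j=1}^N\log\left(x^{2\alpha}-\zeta_j\right),
\qquad \alpha=\frac1g,\quad \ell=\frac kg-\frac12, \label{blz}
\end{equation}
in which the $\zeta_j$ are so chosen that, for every energy, all solutions of
the Schr\"odinger equation are meromorphic at the nonzero poles. They
conjectured that generically the number of such potentials is the number $p(N)$
of partitions of $N$, and that their spectral determinants are the eigenvalues
of $\bA(\lambda)$ at level $N$. B.~Feigin and E.~Frenkel \cite{FF} interpreted
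this as an affine case of the Langlands duality.

Both sides of the conjecture are known to satisfy the same functional relations
\cite{BLZm,MRV,FH}, but these relations have infinitely many formal solutions.
The results closest to ours are due to R.~Conti and D.~Masoero. In \cite{CM1}
they relate monster potentials with large momentum to Wronskians of Hermite
polynomials and obtain the number $p(N)$ up to some technical points. In
\cite{CM2} they classify the solutions of the Bethe equations with real roots
for large momentum; as they point out, the passage from this to the conjecture
is subject to gaps in the earlier literature. D.~Fioravanti and M.~Rossi
\cite{FiR} proposed to recover a potential from Baxter functions with given
analytic properties by inverse scattering, and an approach through the
$q$-deformed algebras was suggested in \cite{FJM}. We know of no earlier
complete proof.

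The purpose of this paper is to prove the conjecture. We start from the integral
formula for $\bT(\lambda)$ and assume nothing about the zeros of its eigenvalues
or their behaviour for large $\lambda$. We show that, in the whole half-plane
$\re g<1/2$ where the integrals converge and for every momentum, each eigenvalue
of $\bT(\lambda)$ is the Stokes multiplier of a monster potential. For generic
parameters this correspondence is a bijection.

The argument is carried out for $g<0$ and then continued analytically. A formal
solution of (\ref{TQ}) may be written as a value of the Baker--Akhiezer function
of a symbol (\ref{symb}) of degree $\alpha=1/g$, and this symbol is the Mellin
transform of a Schr\"odinger operator whose potential is a formal power series.
We regard the Taylor coefficients of its tau function as functions of the
momentum. They turn out to be rational, with a common denominator, and to decay
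at infinity faster and faster; hence the tau function is a polynomial. (The use
of analyticity in the momentum is suggested by the treatment of the vacuum in
\cite{BLZv} and by the recursion for conformal blocks \cite{Z}.) In this way we
get a monster potential with $g$ replaced by $1/g$, and a Birkhoff factorization
converts it into the required one. The upper bound for the number of potentials
is proved in the last part of the paper. The scope of the result is discussed in
remark \ref{rscope}.

\section{The transfer matrix of the quantum KdV hierarchy}

\subsection{Notation}

Unless otherwise stated, $g$ is a nonzero complex number with $\re g<1/2$ and
$k=2\kappa\in\C$. We put $q=e^{2\pi ig}$, $\rho=-\Gamma(1-g)^{-2}$ and
\begin{equation}
\gamma_m(k)=-\frac{4\pi^2\,\Gamma(1-2mg)}
{\Gamma(1-mg)^2\,\Gamma(1-mg+k)\,\Gamma(1-mg-k)},\qquad m\ge1. \label{gamma}
\end{equation}
Our $g,\kappa,q,\rho\lambda$ are the $\beta^2,p,q^2,\lambda^2$ of \cite{BLZ}.
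The Fock space $\F=\C[a_{-1},a_{-2},\dots]$ is graded by $\deg a_{-n}=n$; its
component $\F_N$ has dimension $p(N)$. Set
\[
a_n=\frac{ng}2\frac{\partial}{\partial a_{-n}}\quad(n>0),\qquad
\varphi(x)=\sum_{n\ne0}\frac{a_{-n}}ne^{inx}.
\]

By a \emph{path} we mean an integer-valued step function $h$ on
$\mathbb R/2\pi\Z$ with jumps $\epsilon_a=\pm1$ at points
$0<x_1<\dots<x_{2m}<2\pi$; we write $m=m(h)$. The symbol $\int[dh]$ stands for
summation over $m$, $h(0)$ and the signs, and integration over the $x_a$. To a
path we attach the product of vertex operators
\begin{equation}
V(h)=\prod_{a<b}\Bigl|2\sin\frac{x_a-x_b}2\Bigr|^{2g\epsilon_a\epsilon_b}\;
e^{ik\int_0^{2\pi}h\,dx}\;
{:}\exp\Bigl(-2\sum_a\epsilon_a\varphi(x_a)\Bigr){:}\,. \label{V}
\end{equation}
The contraction of $\varphi(x)$ with $\varphi(y)$ is
$\frac g2\log(1-e^{i(y-x)})$, and
\begin{equation}
1-e^{ix}=\bigl|2\sin\tfrac x2\bigr|\,e^{i(x-\pi\,{\rm sgn}\,x)/2},
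\qquad 0<|x|<2\pi. \label{phase}
\end{equation}
Hence Wick's theorem gives
\begin{equation}
V(h)V(h')=q^{\sum_a\epsilon_ah'(x_a)}\,V(h+h'), \label{prod}
\end{equation}
where the sum runs over the jumps of $h$, and intermediate states are summed in
the sense of Abel. We shall integrate (\ref{prod}) only for a bounded number of
jumps and small $g>0$, when H\"older's inequality justifies the passage to the
limit. The resulting identities extend to other $g$ by analyticity.

\subsection{The transfer matrix and the Baxter operator}

In this notation the transfer matrix of \cite{BLZ} is
\begin{equation}
\bT(\lambda)=e^{-i\pi k}\int_{0\le h\le1}(\rho\lambda)^{m(h)}V(h)\,[dh]
=2\cos\pi k+\sum_{m\ge1}\bT_m\lambda^m. \label{T}
\end{equation}
By rotation invariance it preserves the grading. From now on we fix $N$ and
restrict all operators to $\F_N$. Let $\Pi$ be the involution
$a_n\mapsto-a_n$.

\begin{proposition}\label{pT}
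1) The operators $\bT_m$ are holomorphic in $g,k$ and commute with each other;
$\bT_m(-k)=\Pi\,\bT_m(k)\,\Pi$.

2) For fixed $g<0$ we have
\begin{align}
\|\bT_m\|&\le C_m\,e^{\pi|\im k|}\left(1+|\im k|\right)^{m(2g-1)},
\label{Tbound}\\
\gamma_1^{-1}\bT_1&=1+4g(1-g)(1-2g)Nk^{-2}+O(k^{-3}),\qquad k\to i\infty.
\label{T1}
\end{align}

3) The discriminant of the characteristic polynomial of $\bT_1$ does not vanish
identically in $g,k$.
\end{proposition}

{\em Proof.} Let $0\le h\le1$. By Cauchy's formula the product in (\ref{V}) is
$|\det K|^{2g}$, where $K_{ij}^{-1}=2\sin\frac12(x_i-y_j)$ and $x_i$, $y_j$ are
the upward and the downward jumps. Expanding the determinant, we see that it is
integrable for $0\le\re g<1/2$. Let $l_1,\dots,l_m$ be the lengths of the arcs
where $h=1$. Ptolemy's theorem, applied to each pair of arcs, gives
$|\det K|^{-1}\le\prod l_i$. This settles the convergence for $\re g\le0$ and
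proves (\ref{Tbound}) for $\im k\ge0$. The substitution $h\mapsto1-h$ gives the
symmetry in $k$.

Commutativity is known from \cite{BLZ}; here is a direct check. To write a path
$H$ as $h+h'$ with $0\le h,h'\le1$, we must decide which summand equals $1$ on
each maximal arc where $H=1$. By (\ref{prod}), the coefficient of $V(H)$ in
$\bT(\lambda)\bT(\mu)$ is, up to a constant, a product over these arcs. The
factor is $\lambda+\mu$ if the two neighbouring values of $H$ are equal, and
$(1+q^{\pm1})\sqrt{\lambda\mu}$ otherwise. It is symmetric in $\lambda,\mu$.

Next, let $M(x)$ be the mean value of ${:}e^{2\varphi(y+x)-2\varphi(y)}{:}$ over
$y$, so that
\[
\bT_1=2\pi\rho\int_0^{2\pi}\bigl(2\sin\tfrac x2\bigr)^{-2g}e^{ik(x-\pi)}M(x)\,dx.
\]
With $M=1$ this integral equals $\gamma_1$. Rescale the monomial basis so that
all $a_n$ become proportional to $\sqrt g$, and let
$\mathsf N_n=a_{-n}\partial/\partial a_{-n}$. Then
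\[
M(x)=1-4g\sum_{n>0}\frac{1-\cos nx}n\,\mathsf N_n+O\bigl(|g|^{3/2}x^3\bigr).
\]
In particular, $M(x)=1-2gNx^2+O(x^3)$, and Watson's lemma gives (\ref{T1}). For
$k\notin\Z$ and $g\to0$ the same formula gives
\[
\gamma_1^{-1}\bT_1=1+4g\sum_{n>0}\frac{n\,\mathsf N_n}{k^2-n^2}+O\bigl(|g|^{3/2}\bigr).
\]
For generic $k$ the sum has simple spectrum. $\blacksquare$

\medskip
Let $g$ be real and irrational. The Baxter operator
$\bA(\lambda)=\sum\bA_m\lambda^m$ (the $\bA_+$ of \cite{BLZ}) is determined by
(\ref{TQ}), i.e., by the recursion
\begin{equation}
-4\sin(\pi mg)\,\sin\pi(k+mg)\;\bA_m=\sum_{j=1}^m\bT_j\bA_{m-j},\qquad\bA_0=1.
\label{rec}
\end{equation}
Many of the poles allowed by this recursion are absent.

\begin{proposition}\label{pres}
Let $l,m$ be positive integers with $lm>N$. Then $\bA_m$ is holomorphic at
$k=l-mg$.
\end{proposition}

{\em Proof.} We must show that the r.h.s.\ of (\ref{rec}) vanishes for
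$k=l-mg$. It is meromorphic in $g$, with poles at rational points only, so we
may assume that $g>0$ is small. We use the $q$-oscillator trace of \cite{BLZ},
written as a sum over paths. Put $\zeta=e^{2\pi ik}$, $\mu=q(q-1)^{-2}$ and
$\omega(h)=\prod\mu\bigl(1-q^{h(x_a+0)}\bigr)$, the product being taken over the
upward jumps.

\begin{lemma}\label{losc}
For $\im k>0$, up to any given order in $\lambda$ and for small $g>0$,
\begin{equation}
\bA(\lambda)=(1-\zeta)\int_{h\ge0}\omega(h)(\rho\lambda)^{m(h)}V(h)\,[dh].
\label{osc}
\end{equation}
\end{lemma}

{\em Proof.} Multiply (\ref{T}) by the r.h.s.\ of (\ref{osc}) and collect the
terms with a given nonconstant sum $H$ of the two paths. The summation over the
first path is the trace of a product of matrices, $U_n$ for each jump of $H$
from $n-1$ to $n$ and $U'_n$ for each opposite jump:
\[
U_n=\begin{pmatrix}\mu(1-q^n)&q^{n-1}\\0&\mu(1-q^{n-1})\end{pmatrix},\qquad
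U'_n=\begin{pmatrix}1&0\\q^{1-n}&1\end{pmatrix}.
\]
(The terms in which the second path takes the value $-1$ have zero weight.) The
rows $\xi_n=\bigl(1-q^n,\,(q-1)q^{n-1}\bigr)$ satisfy
$\xi_{n-1}U_n=\mu(1-q^{n-1})\xi_n$ and $\xi_nU'_n=q\xi_{n-1}$. So the matrices
are simultaneously triangularized. Their determinants give the other diagonal
entries, and the trace is $q^{m(H)}\omega(H-1)+q^{-m(H)}\omega(H)$. Since
$V(H)=\zeta V(H-1)$, this is equation (\ref{TQ}). $\blacksquare$

\medskip
Fix the jumps in (\ref{osc}) and sum over $h(0)$. We get geometric series with
ratios $\zeta q^j$, $0\le j\le m$, and at $k=l-mg$ only the one with $j=m$ is
singular. The sum of the values of $h$ after the upward jumps is
\[
mh(0)+\tfrac12m(m+1)-\#\{(i,j):y_j<x_i\}.
\]
Therefore, by (\ref{phase}), the residue of $\bA_m$ is a multiple of the integral
over $[0,2\pi]^{2m}$ of
\[
\frac{\prod_{i<j}\bigl|4\sin\frac{x_i-x_j}2\sin\frac{y_i-y_j}2\bigr|^{2g}}
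{\prod_{i,j}\bigl(1-e^{i(y_j-x_i)}\bigr)^{2g}}\;e^{il\sum(y_j-x_j)}\;
{:}e^{2\sum(\varphi(y_j)-\varphi(x_j))}{:}\,.
\]
(This is a product of two screening operators, cf.\ \cite{Fe}.) Rotate all the
$y_j$ by the same angle. With respect to this angle the integrand has only
Fourier modes of order $\ge lm-N$, because the annihilation operators can remove
a degree at most $N$. Hence the integral vanishes for $lm>N$. Proposition
\ref{pres} is proved.

\section{Monster potentials and the spectrum of the transfer matrix}

\subsection{Stokes multipliers and apparent singularities}

Put $\theta=z\,d/dz$ and $w=\lambda z^g$; on functions of $z$ and $w$ the
operator $\theta$ acts as $z\partial_z+gw\partial_w$. Consider the equation
\begin{equation}
\theta^2\psi=\bigl(z+U(z,w)\bigr)\psi, \label{gen}
\end{equation}
where $U$ is a polynomial in $w$ with coefficients holomorphic at $z=\infty$,
and either $g<0$ or $\deg_wU\le1$. Then $z^{-1/2}U$ is integrable at infinity
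with respect to $dz/z$. By the usual Volterra argument there is a unique solution
$\chi(z,\lambda)$ such that
\[
\chi\sim z^{-1/4}e^{-2\sqrt z},\qquad\theta\chi\sim-z^{1/4}e^{-2\sqrt z},
\qquad z\to\infty,\quad|\arg z|\le\pi,
\]
and it is holomorphic in all parameters. The operator
$(\Omega\psi)(z,\lambda)=\psi(e^{2\pi i}z,q^{-1}\lambda)$ preserves $z$ and $w$
and so acts on solutions. Computing on the rays $\arg z=\mp\pi$, we find that
$\Wr(\chi,\Omega\chi)=-\Wr(\chi,\Omega^{-1}\chi)$ is a nonzero absolute constant
(Wronskians are taken with respect to $\theta$). Hence
\begin{equation}
\Omega\chi+\Omega^{-1}\chi=T(\lambda)\chi \label{stokes}
\end{equation}
with an entire function $T(\lambda)$, the \emph{Stokes multiplier}.

To a monic polynomial $\tau(z)$ we attach the equation
\begin{equation}
\theta^2\psi=\bigl(\kappa^2+z+w+(g\theta-2\theta^2)\log\tau(z)\bigr)\psi.
\label{mon}
\end{equation}
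In the variables $X=\frac2gz^{g/2}$, $\Psi=X^{1/2}\psi$ it reads
\begin{equation}
\Psi''=(u+\lambda)\Psi,\qquad
u=z^{-g}\bigl(\kappa^2-\tfrac{g^2}{16}+z\bigr)-2(\log\tau)''. \label{schr}
\end{equation}
For $g>0$ the substitution $z=(g/2)^2x^{2/g}$ turns it into the Schr\"odinger
equation with potential (\ref{blz}) and energy $-(2/g)^{2-2g}\lambda$.

A pole $X_0$ of a potential $u$ is \emph{apparent} if all solutions are
meromorphic there for all $\lambda$ (or, equivalently, for infinitely many
$\lambda$). By \cite[proposition 3.3]{DG} this holds if and only if, for some
integer $d\ge0$,
\begin{equation}
u=\frac{d(d+1)}{(X-X_0)^2}+\sum_{i\ge0}v_i(X-X_0)^i,\qquad
v_1=v_3=\dots=v_{2d-1}=0. \label{DG}
\end{equation}

\begin{definition}
We call $\tau$ a monster polynomial if its nonzero roots are apparent
singularities of (\ref{mon}); we call it proper if $\tau(0)\ne0$. Multiple roots
are allowed.
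\end{definition}

\begin{theorem}\label{main}
Let $N\ge0$, $\re g<1/2$, $g\ne0$ and $k\in\C$.

1) There exist monster polynomials $\tau_1,\dots,\tau_{p(N)}$ of degree $N$ whose
Stokes multipliers are the eigenvalues of $\bT(\lambda)$ in $\F_N$, counted with
algebraic multiplicities.

2) If $(g,k)$ lies outside a certain algebraic curve, there are exactly $p(N)$
proper monster polynomials of degree $N$, and they may be taken for the
$\tau_i$. Outside a proper analytic subset their Stokes multipliers are distinct.

3) Let $0<g<1/2$ be irrational, $\re k>0$, and $k+mg\notin\Z$ for all $m\ge1$. If
$\tau_i$ is proper, the corresponding eigenvalue of $\bA(\lambda)$ is
$\mathcal D(\lambda)/\mathcal D(0)$, where
$\mathcal D(\lambda)=\lim_{z\to0}z^\kappa\chi(z,\lambda)$ is the spectral
determinant of (\ref{mon}).
\end{theorem}

\begin{remark}\label{rscope}
Assertions 2 and 3 are the conjecture of \cite{BLZm}. The local quantum KdV
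Hamiltonians commute with $\bT(\lambda)$ \cite{BLZ}, so for generic parameters
the monster polynomials label a common eigenbasis of these Hamiltonians. We do
not prove the expected formulae for their eigenvalues as WKB periods, and we do
not treat the hierarchies of higher rank.
\end{remark}

The proof occupies the rest of this part. Two facts which concern the
differential equation alone, proposition \ref{proots} and theorem \ref{tcount},
are postponed until part~4. In subsections \ref{s32}--\ref{s34} the number $g$
is \emph{negative and irrational}.

\subsection{Symbols of complex degree and the formal inverse problem}\label{s32}

Consider the equation
\begin{equation}
\theta^2\psi=\bigl(z+c(w)\bigr)\psi,\qquad
c(w)=\kappa^2+\sum_{n\ge1}c_nw^n, \label{formal}
\end{equation}
where $c$ is a formal series. Modulo $\lambda^{m+1}$ it involves only
$c_1,\dots,c_m$, so $\chi$ and $T$ are defined as series in $\lambda$. For
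$\lambda=0$ we have $\chi=2\pi^{-1/2}K_k(2\sqrt z)$ and $T=2\cos\pi k$. The
coefficient $T_m(k;c)$ of $\lambda^m$ in $T$ is a linear combination of monomials
$c_{n_1}\cdots c_{n_r}$, $\sum n_i=m$, with coefficients entire and even in $k$.
Let $A=\sum A_m\lambda^m$ be obtained from $T$ by the recursion (\ref{rec}).

For $\re s$ large (depending on the order in $\lambda$) define $f$ by
\[
\int_0^\infty\chi\,z^{s-1}dz=\pi^{-1/2}\,\Gamma(s+\kappa)\Gamma(s-\kappa)f(s,\lambda).
\]
Then (\ref{formal}) becomes
\begin{equation}
\begin{gathered}
f(s)-f(s+1)=\sum_{n\ge1}c_n\lambda^nu_n(s)f(s+ng),\\
u_n(s)=\frac{\Gamma(s+\kappa+ng)\Gamma(s-\kappa+ng)}
{\Gamma(s+\kappa+1)\Gamma(s-\kappa+1)}.
\end{gathered}\label{diff}
\end{equation}
Let $D^\beta$ be the shift $s\mapsto s-\beta g$ and put $\alpha=1/g$. Equation
(\ref{diff}) says that $\lambda^{\alpha s}f$ is an eigenfunction, with eigenvalue
$\lambda^{-\alpha}$, of the symbol
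\[
L=D^\alpha-\sum_{n\ge1}c_nu_n(s-1)D^{\alpha-n}.
\]
This is a symbol of the type studied in \cite{PS}, with additive shifts and
meromorphic coefficients.

\begin{proposition}\label{pBA}
For $k\notin\Z+g\Z$ we have $A(\lambda)=f(\kappa,\lambda)$. Explicitly, with
$m_i=n_1+\dots+n_i$ and $m_0=0$,
\begin{equation}
A_m=\sum_{n_1+\dots+n_r=m}\ \sum_{0\le j_1\le\dots\le j_r}\ \prod_{i=1}^r
\frac{c_{n_i}\,\Gamma(j_i+m_ig)\,\Gamma(k+j_i+m_ig)}
{\Gamma(j_i+1+m_{i-1}g)\,\Gamma(k+j_i+1+m_{i-1}g)}. \label{sum}
\end{equation}
The coefficient of $c_m$ in $A_m$ is
\begin{equation}
\alpha_m(k)=\frac{\Gamma(mg)\Gamma(1-2mg)}{\Gamma(1-mg)}\cdot
\frac{\Gamma(k+mg)}{\Gamma(k+1-mg)}, \label{alpham}
\end{equation}
and its coefficient in $T_m$ is $\gamma_m(k)$.
\end{proposition}

{\em Proof.} Near $z=0$ each coefficient of $\chi$ is a series in the powers
$z^{\pm\kappa+j+ng}$, $j,n\ge0$. The coefficient of $z^{-\kappa}$ satisfies
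Baxter's equation by (\ref{stokes}). It also equals the residue of the Mellin
transform at $s=\kappa$, that is, $\pi^{-1/2}\Gamma(k)f(\kappa,\lambda)$. The
asymptotics of $\chi$ and Stirling's formula show that $f(s+j)\to1$
coefficientwise as $j\to+\infty$. Since $u_n(s+j)=O(j^{2ng-2})$, we may sum
(\ref{diff}):
\[
f(s)=1+\sum_{n\ge1}\sum_{j\ge0}c_n\lambda^nu_n(s+j)f(s+j+ng).
\]
Iteration gives (\ref{sum}). The term with $r=1$ is evaluated by Gauss's formula
for ${}_2F_1(1)$. Finally,
$-4\sin(\pi mg)\sin\pi(k+mg)\,\alpha_m=\gamma_m$. $\blacksquare$

\begin{remark}
For $c(w)=\kappa^2+w$ formula (\ref{sum}) is the series of P.~Fendley, F.~Lesage
and H.~Saleur \cite{FLS}. We shall see that the excited states correspond to
rational functions $c(w)$.
\end{remark}

\begin{lemma}\label{lwkb}
As $k\to i\infty$, the coefficient of $c_{n_1}\cdots c_{n_r}$ in $T_m$ is
$O\bigl(e^{\pi|k|}|k|^{2mg-r}\bigr)$.
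\end{lemma}

{\em Proof.} Let $c_n=0$ for $n>m$ and $\kappa=iR$. Then $T$ is an entire
function of the variables $t_n=c_n\lambda^n$. By Cauchy's inequalities it
suffices to prove that $T=O(e^{2\pi R})$ for $|t_n|\le R^{1-2ng}$. Put
$z=R^2e^\eta$. The equation becomes $\psi''=(F+G)\psi$, where $F=R^2(e^\eta-1)$
and $G=O(R)$ for $\re\eta\ge-1$, $|\im\eta|\le\pi$.

We use the Liouville--Green estimate \cite[ch.~6, theorem 11.1]{Ol}. Let
$\xi=\int F^{1/2}d\eta$, and let $\re\xi$ be nondecreasing along a contour. Then
the solution which is asymptotic to $F^{-1/4}e^\xi$ at its initial end has the
form $F^{-1/4}e^\xi(1+\varepsilon)$, where
\[
|\varepsilon|,\ |F^{-1/2}\varepsilon'|\le e^{\mathcal V}-1,\qquad
\mathcal V=\int\bigl|F^{-1/4}(F^{-1/4})''-GF^{-1/2}\bigr|\,|d\eta|.
\]
Take the broken line through $+\infty-i\pi$, $-1-i\pi$, $-1+i\pi$,
$+\infty+i\pi$, and $F^{1/2}=-iR\sqrt{1-e^\eta}$. Here $\mathcal V=O(1)$. The
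function $\re\xi$ is constant on the horizontal parts, and on the vertical one it
increases by
\[
R\int_{-\pi}^\pi\re\sqrt{1-e^{-1+iy}}\,dy=2\pi R.
\]
At the initial end $\Omega\chi$ is asymptotic to a multiple of $F^{-1/4}e^\xi$,
at the final end $\Omega^{-1}\chi$ is asymptotic to a multiple of
$F^{-1/4}e^{-\xi}$, and in both cases the modulus is asymptotic to $|F|^{-1/4}$.
Evaluating at $\eta=-1$ we get $\Wr(\Omega\chi,\Omega^{-1}\chi)=O(e^{2\pi R})$.
By (\ref{stokes}) this Wronskian is a constant multiple of $T$. $\blacksquare$

\medskip
Since the $\bT_m$ commute, proposition \ref{pBA} shows that the triangular system
\begin{equation}
T_m(k;\bc)=\bT_m(k),\qquad m\ge1, \label{inv}
\end{equation}
defines commuting operators $\bc_m(k)$ in $\F_N$, meromorphic in $k$. They are
polynomials in the $\bT_j$, and $A_m(k;\bc)=\bA_m(k)$,
$\bc_m(-k)=\Pi\,\bc_m(k)\,\Pi$.

\begin{proposition}\label{prat}
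The operators $\bc_m$ are rational in $k$, their poles lie in the finite set
\[
S_N=\{\pm(l-ng):\ l,n\ge1,\ ln\le N\},
\]
and $\bc_m=O(k^{1-m})$, $\bc_1=1+O(k^{-2})$ as $k\to\infty$.
\end{proposition}

{\em Proof.} A pole can occur only at a zero $\pm(l-ng)$, $l\ge1$, of some
$\gamma_n$; by symmetry it suffices to consider $k_0=l-ng$. Since $g$ is
irrational, no other $\gamma_j$ vanishes at $k_0$. Hence
$\bc_1,\dots,\bc_{n-1}$ are regular there. Let $ln>N$. Then $\bA_n$ is regular at
$k_0$ by proposition \ref{pres}. The coefficients in formula (\ref{sum}) for
$A_n$ are also regular there, and $\alpha_n(k_0)\ne0$. So $\bc_n$ is regular, and
by (\ref{inv}) so are all the subsequent $\bc_m$.

Now fix $m$ and choose circles $|k|=R_i\to\infty$ which stay at a positive
distance from the sets $\Z-jg$, $j\le m$. By (\ref{Tbound}) and (\ref{rec}) the
operators $\bA_1,\dots,\bA_m$ are bounded on them. For $\re k\ge0$ and $|k|$
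large, the ratio of Gamma functions in the $i$-th factor of (\ref{sum}) is
$O\bigl((1+j_i)^{n_ig-1}\bigr)$, so the coefficients in (\ref{sum}) are bounded;
moreover, $\alpha_j^{-1}=O(k^{1-2jg})$. By induction $\bc_m$ grows at most
polynomially on the right halves of the circles, and by symmetry on the whole
circles. Having finitely many poles, it is rational.

Its order at infinity may be computed on the imaginary axis, where $|\gamma_m|$
is of exact order $e^{\pi|k|}|k|^{2mg-1}$. Assume that $\bc_n=O(k^{1-n})$ for
$n<m$. By (\ref{Tbound}) and lemma \ref{lwkb}, both $\bT_m$ and the terms of
$T_m(k;\bc)$ with $r\ge2$ are $O\bigl(e^{\pi|k|}|k|^{2mg-m}\bigr)$. Hence
$\bc_m=O(k^{1-m})$. The last assertion follows from (\ref{T1}), since
$\bc_1=\gamma_1^{-1}\bT_1$. $\blacksquare$

\subsection{Darboux transformations and polynomiality of the tau function}

Define the series $\sigma(w)$, $\sigma(0)=1$, by
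\begin{equation}
c(w)=\kappa^2+w+(\theta-2\theta^2)\log\sigma(w). \label{sigma}
\end{equation}
Regarding $z$ and $w$ as independent variables, we have a unique formal solution
of (\ref{formal}) of the form
\begin{equation}
\widehat\chi=z^{-1/4}e^{-2\sqrt z}\sum_{j\ge0}z^{-j/2}b_j(w),\qquad b_0=1.
\label{hat}
\end{equation}
It is given by the recursion
\begin{equation}
(2\theta-j-1)\,b_{j+1}=\Bigl(\bigl(\theta-\tfrac j2-\tfrac14\bigr)^2-c\Bigr)b_j.
\label{b}
\end{equation}
In solving (\ref{sigma}) and (\ref{b}) we divide only by the nonzero numbers
$ng(1-2ng)$ and $2ng-j-1$. Hence the Taylor coefficients of $\sigma$ and $b_j$
are polynomials in $\kappa^2$ and the $c_n$. Let $\bs$, $\bb_j$ be the result of
the substitution $c_n=\bc_n$.

\begin{theorem}\label{tpol}
For every $j\ge0$ the series $\bs(w)\bb_j(w)$ is a polynomial in $w$.
\end{theorem}

{\em Proof.} By proposition \ref{prat} the coefficient of $w^n$ in $\log\bs$,
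and hence in $\bs$, is $O(k^{-n/2})$. By (\ref{b}) the coefficient of $w^n$ in
$\bb_j$ is $O(k^{2j-n})$. Thus the coefficient of $w^n$ in $\bs\bb_j$ is a
rational function of $k$ which is $O(k^{2j-n/2})$ and has poles only in $S_N$. It
vanishes for large $n$ because of the following lemma.

\begin{lemma}\label{lpole}
At each point of $S_N$ the orders of the poles of the Taylor coefficients of
$\bs\bb_j$ are bounded.
\end{lemma}

{\em Proof.} We first describe the Darboux transformations of (\ref{formal}) for
generic $k$. There is a unique formal solution
\[
\psi_-=\sum_{i\ge0}\psi_i,\qquad\psi_i=z^{i-\kappa}\phi_i(w),\quad\phi_0(0)=1.
\]
The coefficient of $w^n$ in $\phi_i$ is found from a linear recursion by dividing
by
\begin{equation}
(i+ng)(i+ng-k). \label{den}
\end{equation}
Put $r=\theta\psi_0/\psi_0$ and $B=-z^{-1/2}(\theta-r)$. Since
$\theta^2-c=(\theta+r)(\theta-r)$, the operator $B$ takes solutions of
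(\ref{formal}) to solutions of the same equation with
$c^{(1)}=c-2\theta r+r+\frac14$. It preserves the normalizations of $\chi$ and
$\widehat\chi$ and anticommutes with $\Omega$. Hence
\begin{gather*}
k^{(1)}=k-1,\qquad\sigma^{(1)}=\sigma\phi_0,\qquad T^{(1)}=-T,\\
\widehat\chi^{(1)}=B\widehat\chi,\qquad\psi_-^{(1)}=(k-1)B\psi_-.
\end{gather*}
The composition of $l$ successive transformations is $(-1)^lz^{-l/2}\mathcal M$,
where
\[
\mathcal M=\bigl(\theta-r^{(l-1)}-\tfrac{l-1}2\bigr)\cdots
\bigl(\theta-r^{(1)}-\tfrac12\bigr)(\theta-r).
\]
The coefficients of $\mathcal M$ depend only on $w$, and the series
$\mathcal M\psi_-$ starts with $z^{l-\kappa}$. So $\mathcal M$ annihilates
$\psi_0,\dots,\psi_{l-1}$. By Abel's formula their Wronskian is
$Cz^a\phi_0\phi_0^{(1)}\cdots\phi_0^{(l-1)}=Cz^a\sigma^{(l)}/\sigma$, where
$a=\sum_{i<l}(i-\kappa)$ and $C$ is a nonzero rational function of $k$ alone. We
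obtain a version of Crum's formula \cite{Cr}:
\begin{equation}
\sigma^{(l)}\widehat\chi^{(l)}=(-1)^lC^{-1}z^{-a-l/2}\,\sigma\,
\Wr(\psi_0,\dots,\psi_{l-1},\widehat\chi). \label{crum}
\end{equation}
Coefficientwise all these identities are polynomial in the $c_n$, so they hold
for commuting operators.

By symmetry it suffices to consider a point $k_0=mg-l$ of $S_N$. Let $\bc'$ be
the solution of the inverse problem with shifted momentum,
\[
T_n(k+l;\bc')=(-1)^l\,\bT_n(k),\qquad n\ge1.
\]
None of the $\gamma_n$ vanishes at $k_0+l=mg$. Hence $\bc'$ is regular at $k_0$,
and so are the corresponding $\sigma$ and $\widehat\chi$. For the momentum $mg$
the only denominator (\ref{den}) which vanishes is the one with $(i,n)=(0,m)$. So
all coefficients of the corresponding $\psi_i$ have at most simple poles at
$k_0$. After $l$ Darboux transformations we arrive at a potential with momentum
$k$ and Stokes multiplier $\bT$, which is $\bc$ by the uniqueness in (\ref{inv}).
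The lemma now follows from (\ref{crum}). Theorem \ref{tpol} is proved.

\begin{proposition}\label{pdual}
Let $k$ be purely imaginary and $\im k$ large. Then each eigenvalue of
$\bT(\lambda)$ in $\F_N$ is the Stokes multiplier of an equation (\ref{formal}),
(\ref{sigma}) in which $\sigma$ is a polynomial of degree $N$ whose roots are
apparent singularities.
\end{proposition}

{\em Proof.} Take a common eigenvector of the $\bT_m$ and let $c,\sigma,b_j$ be
the eigenvalues of $\bc,\bs,\bb_j$. By theorem \ref{tpol}, $\sigma$ is a
polynomial whose degree is bounded independently of $k$, and all $\sigma b_j$ are
polynomials. Near a root $w_0$ take $w$ as the independent variable and put
$z=\zeta^2(w/w_0)^{1/g}$, with $\zeta$ as the spectral parameter. The poles of
the $b_j$ have bounded order, and therefore
\[
\zeta^{1/2}e^{2\zeta}\,\widehat\chi\in\C((\zeta^{-1}))((w-w_0)).
\]
This series and its image under $\zeta\mapsto-\zeta$ are two independent
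solutions over the field $\C((\zeta^{-1}))$. Hence the exponents at the regular
singular point $w_0$ are integers, and the coefficient of the logarithm, which is
a polynomial in $\zeta^2$, vanishes. So $w_0$ is apparent.

In the variable $w/g^2$ our equation is (\ref{mon}) with $(g,\kappa)$ replaced by
$(1/g,\kappa/g)$. By proposition \ref{proots} all roots $w_j$ of $\sigma$ are
asymptotic to $\kappa^2/(g-1)$. Consequently
\[
c_1=1-g(1-2g)\sum_jw_j^{-1}=1+4g(1-g)(1-2g)\,k^{-2}\deg\sigma+o(k^{-2}).
\]
Comparison with (\ref{T1}) gives $\deg\sigma=N$. $\blacksquare$

\subsection{The duality of monster potentials}\label{s34}

The poles of the potential just constructed lie on the lines $w={\rm const}$,
while those of (\ref{mon}) lie on the lines $z={\rm const}$.

\begin{proposition}\label{pbirk}
Let $\sigma$ be a polynomial with $\sigma(0)=1$ whose roots are apparent
singularities of (\ref{formal}), (\ref{sigma}). Then there is a proper monster
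polynomial $\tau$ of the same degree and with the same Stokes multiplier.
\end{proposition}

{\em Proof.} On rows $e=(e_1,e_2)$ of functions of $z,w$ put
\[
\nabla e=\theta e+e\begin{pmatrix}0&1\\z+c(w)&0\end{pmatrix};
\]
this is the action of $\theta$ on the expressions $e_1\psi+e_2\theta\psi$. At a
root $w_j$ the Frobenius solutions have coefficients polynomial in the spectral
parameter $z(w/w_j)^{-1/g}$, and their Wronskian is determined by the leading
terms. So there is a fundamental matrix
$\Phi_j\in SL_2\bigl(\C[z]((w-w_j))\bigr)$, and
$(\nabla e)\Phi_j=\theta(e\Phi_j)$. Gluing by means of the $\Phi_j$ \cite{BL}
defines an $SL_2$-bundle $\mathcal E$ on $\C_z\times\mathbb P^1_w$. Its sections
are the rows $e$ which are regular for $w\ne w_j$ and for which $e\Phi_j$ is
regular at $w=w_j$. The operator $\nabla$ preserves them, except for a simple
pole at $w=\infty$.

The restriction of $\mathcal E$ to the $\theta$-invariant line $z=0$ is trivial.
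Otherwise it is $\mathcal O(a)\oplus\mathcal O(-a)$ with $a>0$, and the map
$\mathcal O(a)\to\mathcal O(1-a)$ induced by $\nabla$ is zero. An invariant line
subbundle gives a rational solution of $\theta r+r^2=c(w)$, which is impossible
since $c\sim w$ at infinity. Hence $\mathcal E$ is trivial over a Zariski
neighbourhood of $z=0$, and over it there is a unique section $e$ equal to
$(1,0)$ at $w=\infty$. As $w\to\infty$ we have
\[
\nabla e=\bigl(O(1),\,1+O(w^{-1})\bigr),\qquad
\nabla^2e=\bigl(w+O(1),\,O(1)\bigr).
\]
Let $\mathcal G$ be the matrix with rows $e,\nabla e$. Its determinant is regular
on $\mathbb P^1_w$ and so equals $1$. Differentiating this equality we get
$\nabla^2e=We$. The function $W=\det(\nabla^2e,\nabla e)$ is regular for finite
$w$ and is $w+O(1)$ at infinity. Thus $\mathcal G\in SL_2(\C(z,w))$ transforms
(\ref{formal}) into an equation
\begin{equation}
\theta^2\psi=\bigl(w+\tilde c(z)\bigr)\psi,\qquad\tilde c\in\C(z). \label{new}
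\end{equation}

The matrix $\mathcal G$ is regular at the origin, where the vector field $\theta$
vanishes; hence $\tilde c(0)=\kappa^2$. On the line $w=0$ it transforms
$K_k(2\sqrt z)$ into a solution asymptotic to ${\rm const}\cdot z^be^{-2\sqrt z}$;
hence $\tilde c=z+O(1)$ at infinity. Near a pole of $\tilde c$ the curve
$w=\lambda z^g$ avoids the roots $w_j$ for all but finitely many $\lambda$, so
this pole is apparent. Comparing principal parts by means of (\ref{DG}), we see
that (\ref{new}) is equation (\ref{mon}) for a proper monster polynomial $\tau$.

Let $\tilde\chi$ be the normalized decaying solution of (\ref{new}). The
coefficients of $e_1\chi+e_2\theta\chi$, as a series in $\lambda$, decay
exponentially, so this series equals $\nu(\lambda)\tilde\chi$ with $\nu(0)\ne0$.
Since $\Omega$ preserves $e$, relation (\ref{stokes}) gives
\[
\nu(q^{-1}\lambda)\,\Omega\tilde\chi+\nu(q\lambda)\,\Omega^{-1}\tilde\chi
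=T(\lambda)\nu(\lambda)\,\tilde\chi.
\]
Taking the Wronskian with $\tilde\chi$ we get $\nu(q^{-1}\lambda)=\nu(q\lambda)$.
So $\nu$ is constant and the two Stokes multipliers coincide.

It remains to compare the degrees. Put $z=yt^2$, $w=(1-y)t^2$. In the field
$\C(y)((t^{-1}))$ both potentials have the form $t^2+\kappa^2+gd+O(t^{-2})$, with
$d=\deg\sigma$ and $d=\deg\tau$, respectively. The corresponding Riccati
equations have unique solutions $r,\tilde r$ with leading term $t$, and
\[
\tilde r-r=\tfrac g2(\deg\tau-\deg\sigma)\,t^{-1}+O(t^{-2}).
\]
On the other hand, $\tilde r-r=\theta\log(e_1+e_2r)$. The coefficient of $t^{-1}$
gives
\[
\tfrac g2(\deg\tau-\deg\sigma)=(1-g)\,y(1-y)\,h'-\tfrac12\bigl(g+(1-g)y\bigr)h
\]
for some rational function $h(y)$. A finite pole of $h$ would produce a pole of
the r.h.s.\ (at $y=0,1$ we use that $g$ is irrational), and a nonzero polynomial
$h$ would produce a polynomial of degree $\deg h+1$. Hence $h=0$, as desired.
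$\blacksquare$

\subsection{Analytic continuation and the end of the proof}

By (\ref{DG}), the triples $(g,k,\tau)$ in which $\tau$ is a proper monster
polynomial of degree $N$ form a constructible set. By theorem \ref{tcount}, over
the complement of an algebraic curve in the $(g,k)$-plane this set is an
unramified covering of degree at most $p(N)$. Let $\mathcal U$ be the part of
this complement where $\re g<1/2$; it is connected.

Take a negative irrational $g$ for which neither the equation of the curve nor
the discriminant of $\bT_1$ vanishes identically in $k$; by proposition \ref{pT}
this excludes only countably many values. For all large imaginary $k$ outside a
discrete set, $\bT(\lambda)$ has $p(N)$ distinct eigenvalues. By propositions
\ref{pdual} and \ref{pbirk} they are Stokes multipliers of proper monster
polynomials of degree $N$. So the degree of the covering is $p(N)$, and at these
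points
\begin{equation}
\det\Bigl(y_0-\sum_{n=1}^my_n\bT_n\Bigr)
=\prod_\tau\Bigl(y_0-\sum_{n=1}^my_nT_n(\tau)\Bigr) \label{det}
\end{equation}
for all $m$ and $y_0,\dots,y_m$, where $T_n(\tau)$ are the Taylor coefficients of
the Stokes multiplier of (\ref{mon}). Both sides are holomorphic on $\mathcal U$.
Continuing first in $k$ and then in $g$, we get (\ref{det}) on the whole of
$\mathcal U$. Together with proposition \ref{pT} this proves assertion 2.

An arbitrary point $(g,k)$ is a limit of points of $\mathcal U$. By proposition
\ref{proots}, along a subsequence all $p(N)$ polynomials converge. The monodromy
along a small circle around a nonzero root of a limit polynomial is trivial, so
the limits are monster polynomials. Passing to the limit in (\ref{det}) we obtain
assertion 1.

Under the assumptions of assertion 3 the solutions of (\ref{mon}) behave as
$z^{\pm\kappa}$ at the origin. The entire function $\mathcal D$ is not
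identically zero, since $\chi$ and $\Omega\chi$ are independent. By
(\ref{stokes}) it satisfies Baxter's equation. If its Taylor series starts with
$\lambda^m$, then $\sin(\pi mg)\sin\pi(k+mg)=0$, and so $m=0$. Hence
$\mathcal D(\lambda)/\mathcal D(0)$ is the solution of the recursion (\ref{rec}).
Theorem \ref{main} is proved.

\section{The number of monster potentials}

In this part $g$ is any complex number different from $0$ and $1$. The
condensation of the roots for large momentum, and the resulting link with the
harmonic oscillator, were found in \cite{CM1}. We need an estimate which allows
multiple roots.

\begin{proposition}\label{proots}
The roots of a proper monster polynomial of degree $N$ satisfy
\[
|z_j-z_*|\le C(1+|\kappa|)^{3/2},\qquad
z_*=\frac g{1-g}\Bigl(\kappa^2-\frac{g^2}{16}\Bigr),
\]
where $C$ depends only on $N$ and, locally uniformly, on $g$.
\end{proposition}

{\em Proof.} Let $z_j$ be the distinct roots and $n_j$ their multiplicities. We
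have
\[
(g\theta-2\theta^2)\log\tau=\sum_jn_j\phi(z/z_j),\qquad
\phi(x)=\frac{gx}{x-1}+\frac{2x}{(x-1)^2}.
\]
Put $\Phi=x\phi'-g\phi$. The condition $v_1=0$ in (\ref{DG}) reads
\begin{equation}
(1-g)(z_i-z_*)+\sum_{j\ne i}n_j\Phi(z_i/z_j)=O(1), \label{bethe}
\end{equation}
where the r.h.s.\ comes from the term $j=i$ and depends only on $g$ and $n_i$.
The function $\Phi$ is bounded away from the point $1$, and
$\Phi(e^\eta)=-4\eta^{-3}-3g\eta^{-2}+O(\eta^{-1})$. Hence the singular part of
$e^{-3g\eta/4}\Phi(e^\eta)$ is odd.

Suppose that along a sequence of monster polynomials $\Delta=|z_1-z_*|$ satisfies
$\Delta(1+|\kappa|)^{-3/2}\to\infty$. Put $\delta=\min(1,\Delta/|z_1|)$. Passing
to a subsequence, we may assume that $|z_i/z_1-1|/\delta$ tends to zero for $i$
in a set $I$ and is bounded from below for $i\notin I$. Add the equations
(\ref{bethe}), $i\in I$, with weights $n_i(z_i/z_1)^{-3g/2}$. The singular parts
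of the terms with $j\in I$ cancel in pairs, the terms with $j\notin I$ are
$O(\delta^{-3})$, and $z_i-z_*\sim z_1-z_*$ for $i\in I$. Since
$|z_1|\le\Delta+|z_*|$, we get
\[
\Delta=O(\delta^{-3})=O\bigl(1+(1+|\kappa|)^6\Delta^{-3}\bigr),
\]
which contradicts our assumption. $\blacksquare$

\begin{theorem}\label{tcount}
For fixed $g$ and all sufficiently large $|\kappa|$ there are at most $p(N)$
proper monster polynomials of degree $N$.
\end{theorem}

{\em Proof.} Put $z=z_*(1+\varepsilon\xi)^{2/g}$, where
$\varepsilon^{-4}=8(1-g)g^{-4}z_*$; thus $\xi$ is an affine function of $X$. By
proposition \ref{proots} the roots of $\tau$ correspond to bounded values
$\xi_j$. Let $P=\prod(\xi-\xi_j)^{n_j}$. Equation (\ref{schr}) becomes
\[
\Psi_{\xi\xi}=\bigl(\xi^2-2(\log P)''+U_\varepsilon(\xi;P)+E\bigr)\Psi,
\]
where $E$ is an affine function of $\lambda$. The function $U_\varepsilon$ is
holomorphic in $\xi$ and in the coefficients of $P$, and it is $O(\varepsilon)$
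uniformly on bounded sets.

If $P$ is a limit of such polynomials as $\kappa\to\infty$, then all poles of
\[
u=\xi^2-2(\log P)''
\]
are apparent. By the theorem of A.~Oblomkov \cite{Ob}, a polynomial $P$ with this
property is proportional to the Wronskian of Hermite polynomials
$H_{m_1},\dots,H_{m_s}$, $0<m_1<\dots<m_s$. Its degree is $\sum(m_i-i+1)$, so
there are at most $p(N)$ possible limits.

Suppose that the theorem is false. Then along a sequence $\kappa\to\infty$ we
have two different polynomials $P_1,P_2$ with the same limit $P$. We may assume
that $(P_1-P_2)/\|P_1-P_2\|$ tends to a polynomial $\dot P\ne0$, of degree less
than $N$. The difference of the two potentials, divided by $\|P_1-P_2\|$, then
tends to
\[
\dot u=-2(\dot P/P)''\ne0.
\]
The solutions of both equations are single-valued on a small circle around a root
of $P$. By Lagrange's identity, the integral over this circle of the difference
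of the potentials times a solution of each equation is zero. In the limit we see
that $\dot u$ satisfies, at each root of $P$, the condition
\begin{equation}
\Res f\Psi^2=0\quad\text{for all $E$ and all solutions of }\Psi''=(u+E)\Psi.
\label{tan}
\end{equation}

\begin{lemma}\label{lloc}
If $u$ has an apparent singularity at a point and a meromorphic germ $f$
satisfies (\ref{tan}) there, then $\Res f=\Res\xi f=0$.
\end{lemma}

{\em Proof.} We may assume that the point is $\xi=0$, and use induction on the
integer $d$ in (\ref{DG}). Let $d=0$, and take $E=\zeta^2$, $\Psi(0)=1$,
$\Psi'(0)=\zeta$. If $f$ has a pole of order $e$, then $\Res f\Psi^2$ is a
polynomial in $\zeta$ of exact degree $e-1$. So $f$ is holomorphic.

In general, by variation of constants, (\ref{tan}) means that the equation with
potential $u+\epsilon f$ over $\C[\epsilon]/(\epsilon^2)$ has a basis of
meromorphic solutions. Take a solution $\Psi_0+\epsilon\dot\Psi_0$ with $E=0$ and
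$\Psi_0\sim\xi^{-d}$, and perform the Darboux transformation. The new potential
is
\[
u-2(\log\Psi_0)''+\epsilon\bigl(f-2(\dot\Psi_0/\Psi_0)''\bigr).
\]
It has a basis of meromorphic solutions for $E\ne0$, hence for all $E$, and $d$
has decreased by one. A second derivative contributes to neither of the two
residues. $\blacksquare$

\medskip
Consider the nonzero rational functions which vanish at infinity, have poles only
at the roots of $P$ and satisfy (\ref{tan}) there; $\dot u$ is one of them.
Choose such a function $f\sim\xi^n$ with the largest $n<0$. By lemma \ref{lloc}
and the residue theorem, $n\le-3$ and $f$ has a rational primitive $F$ vanishing
at infinity. The operator of the second Gelfand--Dickey bracket,
$\mathcal K=\partial^3-4u\partial-2u'$, is skew-symmetric and satisfies
$\mathcal K(\Psi^2)=4E(\Psi^2)'$. Therefore
\[
\Res(\mathcal KF)\Psi^2=-4E\Res F(\Psi^2)'=4E\Res f\Psi^2=0.
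\]
Thus $\mathcal KF$ also satisfies (\ref{tan}). But
$\mathcal KF\sim-4\frac{n+2}{n+1}\,\xi^{n+2}$ and $n+2<0$, which contradicts the
choice of $f$. Theorem \ref{tcount} is proved.

\end{document}
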